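\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\negl}{\mathsf{neg}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\TV}[1]{\lVert #1\rVert_{\rm TV}}

\begin{document}
\title{Mixing times for driven lattice gases with Gibbs equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study conservative particle systems on a circle of $N$ sites with finitely many states per site, translation invariant local rates, and a finite range Gibbs measure as equilibrium. We prove that the total variation mixing time is of order $N^{3/2}$, up to poly-logarithmic factors, whenever the second derivative of the average current does not vanish. This establishes a conjecture of Jara for all such systems, including the Katz--Lebowitz--Spohn model at any temperature. No integrability, monotonicity or product structure is assumed. The proof uses a dyadic transport between equilibrium measures, under which the dynamics becomes a TASEP up to errors controlled by the entropy production.
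\end{abstract}
\maketitle

\section{Introduction}

A one-dimensional particle system with one conserved quantity and a nonlinear current is expected to belong to the Kardar--Parisi--Zhang (KPZ) universality class. In particular, a system of size $N$ should reach equilibrium in time $N^{3/2}$. For the totally asymmetric simple exclusion process (TASEP), this was proved by Schmid on the segment in the maximal current phase \cite{S}, and by Schmid and Sly on the circle \cite{SS}. Both papers record a conjecture of Jara: every particle conserving system on the circle with nice local interactions, whose average current has a non-zero second derivative, mixes in time $N^{3/2}$ up to poly-logarithmic factors.

The proofs for the TASEP rest on last passage percolation. A general system has no such representation and no monotone coupling. Moreover, its equilibrium differs from that of the TASEP, so the two generators cannot be compared directly. In this paper, we prove Jara's conjecture for every locally irreducible system with finitely many states per site whose equilibrium is a finite range Gibbs measure.

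\subsection{Model and results}

Let $\mathbb A$ be a finite set, and let $\mathsf n\colon\mathbb A\to\{0,\dots,n_*\}$ be onto, where $n_*\ge1$. We call $\mathsf n(a)$ the number of particles in the state $a$. Let $\Omega_{N,k}$ be the set of $\eta\in\mathbb A^{\Z_N}$ with $k$ particles. Fix a range $r$ and rates $c(\xi,\xi')\ge0$ for $\xi,\xi'\in\mathbb A^r$, which vanish unless $\xi$ and $\xi'$ contain equally many particles. The \textbf{lattice gas} $(\eta_t)_{t\ge0}$ has generator
\[
\cL=\sum_{x\in\Z_N}\cL_x,\qquad \cL_xf(\eta)=\sum_{\xi}c\big((\eta_{x+1},\dots,\eta_{x+r}),\xi\big)\big[f(\eta^{x,\xi})-f(\eta)\big],
\]
where $\eta^{x,\xi}$ has $\xi$ written on the sites $x+1,\dots,x+r$. We write $\eta'\sim_x\eta$, and speak of an \textbf{elementary move}, if $\eta,\eta'\in\Omega_{N,k}$ agree outside $\{x,x+1\}$. We assume the following for all large $N$ and all $k$.
\begin{itemize}
\item[(A1)] For a fixed function $\mathsf H\colon\mathbb A^{r+1}\to\R$, the Gibbs measure
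\[
\pi(\eta)\propto\exp\Big(-\sum_x\mathsf H(\eta_x,\dots,\eta_{x+r})\Big)
\]
on $\Omega_{N,k}$ is stationary.
\item[(A2)] For a fixed $r'$, any two configurations $\eta'\sim_x\eta$ are joined by at most $r'$ transitions of positive rate within distance $r'$ of $x$. Each transition may be used in either direction.
\end{itemize}
For $u\in(0,n_*)$, let $\pi^u$ be the Gibbs measure on $\mathbb A^\Z$ for $\mathsf H$, with the chemical potential chosen to give density $u$. The \textbf{average current} is the analytic function
\[
j(u)=\sum_{\xi,\xi'}\pi^u(\xi)\,c(\xi,\xi')\sum_{i=1}^ri\,\big(\mathsf n(\xi'_i)-\mathsf n(\xi_i)\big).
\]
For $\varepsilon\in(0,1)$, the \textbf{mixing time} is
\[
t^{N,k}_{\rm mix}(\varepsilon)=\inf\Big\{t\ge0\colon\max_{\eta\in\Omega_{N,k}}\TV{\P(\eta_t\in\cdot\mid\eta_0=\eta)-\pi}<\varepsilon\Big\}.
\]
Our first result is the upper bound in Jara's conjecture.

\begin{theorem}\label{thm:upper}
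Assume \textup{(A1)} and \textup{(A2)}. Let $k/N\to\rho\in(0,n_*)$ with $j''(\rho)\ne0$. There is a constant $C$ such that for all $\varepsilon\in(0,1)$ and all sufficiently large $N$,
\[
t^{N,k}_{\rm mix}(\varepsilon)\le N^{3/2}(\log N)^{C}.
\]
\end{theorem}

The second result shows that the exponent is sharp.

\begin{theorem}\label{thm:lower}
Under the same assumptions, there is a constant $C$ such that for all $\varepsilon\in(0,1)$ and all sufficiently large $N$,
\[
t^{N,k}_{\rm mix}(\varepsilon)\ge N^{3/2}(\log N)^{-C}.
\]
\end{theorem}

The current vanishes at both extreme densities. Hence, unless $j\equiv0$, the theorems apply to all densities outside a discrete subset of $(0,n_*)$. The standard example is the Katz--Lebowitz--Spohn model \cite{KLS}. Here $\mathbb A=\{0,1\}$, and a particle jumps from $x$ to an empty site $x+1$ at rate $1+\gamma$, $1+\gamma'$, $1-\gamma'$, $1-\gamma$ when $(\eta_{x-1},\eta_{x+2})$ equals $00$, $10$, $01$, $11$, respectively, with $|\gamma|,|\gamma'|<1$. Its equilibrium is an Ising measure. The theorems also cover finite range and speed change exclusion processes with Bernoulli equilibria, and systems satisfying (A1) and (A2) with several particles per site, several lanes or internal states.

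\subsection{Related work}

The scale $N^{3/2}$ was predicted by Gwa and Spohn from the Bethe ansatz \cite{GS}. Apart from \cite{S,SS}, mixing times at this scale were obtained for the open ASEP in \cite{FS}. Scaling limits of integrable models on the circle are constructed in \cite{ACS,BLL}. For general lattice gases with $\mathbb A=\{0,1\}$, the logarithmic Sobolev inequality \cite{Y} gives an upper bound of order $N^2\log N$.

The idea of comparing a non-integrable system with the TASEP through Dirichlet forms goes back to Sethuraman \cite{Set} and to Quastel and Valk\'o \cite{QV1}. They treat the diffusivity of finite range exclusion processes, and Quastel and Sarkar later compared transition probabilities \cite{QS}. For speed change processes with Bernoulli equilibria, \cite{QV2} bounds the diffusivity between $t^{1/4}$ and $t^{1/2}$ in the sense of Laplace transforms. These comparisons are between processes with the same equilibrium.

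We use several classical ideas: the entropy method of \cite{GPV}, the scale by scale replacement in the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, the dyadic quantile coupling of Koml\'os, Major and Tusn\'ady \cite{KMT}, and Oleinik's one-sided bound for conservation laws. Integrability enters only through results on the TASEP from \cite{BHS,LR,SS}.

\subsection{Intuition for the $N^{3/2}$-mixing time using entropy production}

Let $I$ be the rate at which relative entropy is dissipated, and let $\delta$ be the largest significant deviation of the density from its mean. We construct a change of variables under which the law of the lattice gas evolves like that of a TASEP with two perturbations. The first is a control which costs $I$ per unit time. The second is an additional velocity of the height function of order $\delta^3$, caused by the cubic terms in the current and the free energy. A deviation of size $\delta$ leads to a shock, which dissipates entropy at rate $\delta^3$. So the second perturbation is also paid for by $I$. The TASEP forgets its initial state in time $N^{3/2}$. Hence the lattice gas must dissipate a poly-logarithmic fraction of its entropy within that time.

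\subsection{Outline of the paper}

Section \ref{sec:gas} collects properties of the lattice gas, and Section \ref{sec:tasep} contains the estimates for the TASEP. In Section \ref{sec:GL}, we couple a lattice gas to a field with independent continuous increments. Section \ref{sec:transport} constructs the transport between two such fields. We prove Theorem \ref{thm:upper} in Section \ref{sec:upper} and Theorem \ref{thm:lower} in Section \ref{sec:lower}.

\subsection{Open questions}

Our method loses logarithmic factors in many places, and we expect them to be artifacts.

\begin{conjecture}
In the setting of Theorem \ref{thm:upper}, the mixing time is of order $N^{3/2}$, and there is no cutoff.
\end{conjecture}

The method needs (A1). For rates whose stationary measure is not a finite range Gibbs measure, we prove nothing.

\section{The lattice gas as an interacting particle system}\label{sec:gas}

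Reflecting the circle if necessary, we assume $j''(\rho)<0$. From now on, $\rho$ denotes $k/N$. All constants are uniform for $\rho$ near its limit. We set $b=\lceil\log^2N\rceil$ and $L=b^{60}$, and let $m$ be the power of two with
\[
R:=N/m\in[L^3,2L^3).
\]
The letter $\Lambda$ denotes a power of $\log N$ whose exponent may change from line to line. A quantity is \textbf{negligible}, written $\negl$, if it is $O(N^{-C})$ for every $C$.

\subsection{Height functions and flatness}

A \textbf{height function} of $\eta$ satisfies $h(0)\in\Z$ and $h(x)-h(x-1)=\mathsf n(\eta_x)-\rho$. It is periodic, and we interpolate it linearly. A transition is taken to change $h$ only between the sites it rewrites. This defines $(h_t)_{t\ge0}$. Outside an event of negligible probability, $\max|h_t-h_0|$ is at most $b$ for $t\le1$, and at most $Ct$ for $t\ge b$.

We write $\|h\|=\max h-\min h$. Lipschitz functions of heights always refer to this seminorm. A function $h$ is \textbf{$(A,\delta)$-flat} if
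\[
|h(x)-h(y)|\le A|x-y|^{1/2}+\delta|x-y|\qquad\text{for all }x,y\in\Z .
\]
Let $\delta(\eta)$ be the maximum of $N^{-1/2}$ and of all slopes $|h(x)-h(y)|/|x-y|$ over integers with $0<|x-y|\le N$ and $|h(x)-h(y)|\ge b|x-y|^{1/2}$. Then $h$ is $(b,\delta(\eta))$-flat. We set
\[
\cG_a=\big\{\eta\colon|h(x)-h(y)|\le ab|x-y|^{1/2}\text{ whenever }|x-y|\le2R\big\},\qquad\cB=\cG_1^c,
\]
and $X(\mu)=\mu(\delta^3)$. Note that $\mu(\cB)\le\Lambda X(\mu)$ and $N\mu(\delta^2)\le N^{3/2}X(\mu)$. We will detect large slopes through $D_nh(x)=2h(x)-h(x-n)-h(x+n)$.

\begin{lemma}\label{lem:doubling}
If $D_nh\le\epsilon n$ for $n=n_0,2n_0,\dots,2^{i-1}n_0$, then the slope of $h$ over any interval of length $n_0$ is at most $i\epsilon/2+\|h\|/(2^in_0)$ in absolute value.
\end{lemma}

\begin{proof}
Doubling an interval to the right lowers its slope by at most $\epsilon/2$. Doubling it to the left raises its slope by at most $\epsilon/2$.
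\end{proof}

\subsection{Invariant measures and current}

Under $\pi^u$, the words $\alpha_x=(\eta_{x-r+1},\dots,\eta_x)$ form a Markov chain. It satisfies Doeblin's condition uniformly in $u$, because the interaction across a bond is bounded. So Hoeffding's inequality holds for sums of local functions, uniformly in $u$.

Let $Q_\lambda$ be the transfer matrix on $\mathbb A^r$, in which a step has weight $e^{-\mathsf H+\lambda(\mathsf n-\rho)}$. For complex $\lambda$ near $0$, it has a simple leading eigenvalue $e^{\psi(\lambda)}$ with holomorphic right and left eigenvectors $\mathsf r,\mathsf l$, normalized by $\mathsf l\cdot\mathsf r=1$. Adding a constant and a chemical potential to $\mathsf H$, we arrange $\psi(0)=\psi'(0)=0$. Put $\chi=\psi''(0)>0$. Since $\mathsf n$ is onto, $Q_{it}$ has spectral radius less than one for $t\notin2\pi\Z$.

Fix a smooth even function $\omega$ which decreases on $[0,\infty)$, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. For $\mathsf a$ holomorphic near $0$, real $n$ and a small constant $c_0$, let
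\[
\la\mathsf a\ra_n(y)=\frac1{2\pi}\int\omega(t/c_0)\,\mathsf a(it)\,e^{n\psi(it)-ity}\,dt .
\]
Its moments are the derivatives of $\mathsf ae^{n\psi}$ at $0$. Moving the contour to the saddle point gives
\begin{equation}\label{eq:saddle}
\la\mathsf a\ra_n(y)=\frac{e^{-y^2/2\chi n}}{\sqrt{2\pi\chi n}}\big(\mathsf a(0)+O(n^{-1/5})\big)\qquad\text{for }|\mathrm{Re}\,y|\le3n^{3/5},\ |\mathrm{Im}\,y|\le\sqrt n .
\end{equation}
Cauchy's formula then controls the derivatives. The region $|y|\ge n^{3/5}/3$ contributes $O(e^{-cn^{1/5}})$ to all sums and integrals below. Let $Z_n^{\alpha\beta}(y)$ be the total weight of the paths of $n$ steps from $\alpha$ to $\beta$ with height increment $y$. Fourier inversion gives
\begin{equation}\label{eq:fourier}
Z_n^{\alpha\beta}=\la\mathsf r(\alpha)\mathsf l(\beta)\ra_n+O(e^{-cn}),\qquad
\la\mathsf a\ra_n*\la\mathsf a'\ra_{n'}=\la\mathsf a\mathsf a'\ra_{n+n'}+O(e^{-c\min(n,n')}).
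\end{equation}
By Poisson summation, the convolution may be taken over $\R$ or over any translate of $\Z$. If a local function $\Theta$ is inserted in the middle of the path, the symbol in the first formula is multiplied by the continuation of $\hat\Theta(\lambda)=\pi^{\rho+\psi'(\lambda)}(\Theta)$. By \eqref{eq:saddle} and \eqref{eq:fourier}, conditioning on the number of particles costs only a polynomial factor. In particular, $\pi(\delta>N^{-1/2})$ is negligible.

Let $\cL_x^*$ be the adjoint of $\cL_x$ in $L^2(\pi)$. The local function $\cL_x^*1$ sums to zero over every large circle, hence over every closed walk of the de Bruijn graph. So there is a local function $\Theta$, with translates $\Theta_x$, such that
\begin{equation}\label{eq:onsager}
\cL_x^*1=\Theta_x-\Theta_{x+1},\qquad\hat\Theta'(\lambda)=-j(\rho+\psi'(\lambda)).
\end{equation}
The second identity follows by summation by parts:
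\[
j=\sum_yy\,\mathrm{Cov}(\cL_0^*1,\mathsf n(\eta_y))=-\sum_y\mathrm{Cov}(\Theta_0,\mathsf n(\eta_y)).
\]

\subsection{Entropy production}

For a measure $\mu=f\pi$, define
\[
H(\mu)=\pi(f\log f),\qquad I(\mu)=\sum_{x,\eta}\pi(\eta)\sum_{\eta'\sim_x\eta}\big(\sqrt{f(\eta')}-\sqrt{f(\eta)}\big)^2 .
\]
Any two words of the same length with equally many particles are joined by elementary moves, and a bounded modification changes $\pi$ by a bounded factor. So $I$ controls the analogous sum over all modifications of bounded range. Let $E_J$ be the conditional expectation under $\pi$ given the configuration outside an interval $J$.

\begin{lemma}\label{lem:fisher}
We have:
\begin{enumerate}
\item[(i)] $I(\mu e^{t\cL})\le CI(\mu)$ for $t\le1$.
\item[(ii)] $I(1_{\cB^c}\mu)\le C(I(\mu)+\mu(\cB))$.
\item[(iii)] $\sum_{|J|=\ell}\pi\big((\sqrt f-E_J\sqrt f)^2\big)\le C\ell^CI(\mu)$ for $2\le\ell\le N/2$.
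\end{enumerate}
\end{lemma}

\begin{proof}
(i) The density evolves under the Markov generator $\cL^*$, which has bounded local rates. Fix $x$ and an involution $\eta\mapsto\eta'$ interchanging two words on $\{x,x+1\}$ with equally many particles. Let $\Psi(\eta)=(\sqrt{f(\eta')}-\sqrt{f(\eta)})^2$. Couple the chains started from $\eta$ and $\eta'$ so that they make the same transitions far from $x$. Since $(\sqrt u-\sqrt v)^2$ is convex, $\partial_t\Psi$ is at most the far part of $\cL^*$ applied to $\Psi$, plus boundedly many squared differences of $\sqrt f$ between modifications of $\eta$ near $x$. By stationarity, the first term has mean at most $C\pi(\Psi)$. Summing gives $\partial_tI\le CI$.

(ii) For $\eta'\in\cB$, fix an interval on which the bound defining $\cG_1$ fails. Only elementary moves at its two ends can lead to some $\eta\notin\cB$. For those, use $f(\eta)\le2f(\eta')+2(\sqrt{f(\eta')}-\sqrt{f(\eta)})^2$.

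(iii) We use canonical paths, encoded as in \cite{JS}. Let $\eta,\eta'$ agree outside $J$, and treat the excursions of $h'-h$ from left to right. By the mountain climbing theorem \cite{W}, two points can start at the extremum of an excursion and move to its two ends while keeping equal heights. This gives a sequence of at most $C\ell^4$ sets $S$, leading from $\emptyset$ to $J$, with the following properties. Each is a union of at most two intervals, consecutive sets differ in at most $C$ sites, and the numbers of particles of $\eta$ and $\eta'$ in $S$ differ by at most $C$.

Exchange $\eta$ and $\eta'$ on $S$, and alter at most $C$ sites to restore the particle numbers. The resulting $\xi,\xi'$ satisfy $\pi(\eta)\pi(\eta')\le C\pi(\xi)\pi(\xi')$, and they determine $\eta,\eta'$ up to $C\ell^C$ choices. Consecutive configurations $\xi$ differ in at most $C$ sites. To pass between them, carry these letters together by adjacent transpositions, rewrite them by elementary moves, and carry them back. By translation invariance, the Gibbs weight changes by a bounded factor on the way. So the paths have polynomial length and congestion.
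\end{proof}

Let $\mu_t$ be the law of $\eta_t$, and write $H_t,I_t,X_t$ for the corresponding quantities. The inequality $\log u\le2(\sqrt u-1)$ and (A2) give $-\partial_tH_t\ge cI_t$. So by Lemma \ref{lem:fisher}(i),
\begin{equation}\label{eq:production}
I_n\le C(H_{n-1}-H_n).
\end{equation}
We also get a form of local equilibrium. Suppose that $0\le q_J\le1$ and $E_Jq_J\le\negl$ for all intervals $J$ of some length $\ell\le\Lambda$. Since $f\le2(E_J\sqrt f)^2+2(\sqrt f-E_J\sqrt f)^2$, Lemma \ref{lem:fisher}(iii) gives
\begin{equation}\label{eq:loceq}
\sum_J\mu(q_J)\le\Lambda I(\mu)+\negl .
\end{equation}

\section{The TASEP on the circle as a corner growth model}\label{sec:tasep}

In this section $N$ is even, and $(\zeta_t)$ is the TASEP with $N/2$ particles. Its equilibrium $\pi'$ is uniform, its semigroup is $P_t$, and its height function $h^\zeta$ has steps $\pm\frac12$. A \textbf{corner} is a local maximum of $h^\zeta$. At rate one, the height at a corner $x$ drops by one, giving $\zeta^x$. Let $\nabla_xg(\zeta)=g(\zeta^x)-g(\zeta)$ at corners and $\nabla_xg=0$ elsewhere. Put $\cT=\sum_x\nabla_x$ and $\Gamma g=\sum_x(\nabla_xg)^2$.

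\subsection{Roots and regular functions}

Each corner at time $0$ is its own \textbf{root}. Corners created by a jump at $x$ inherit the root of $x$. We call $g$ \textbf{$\theta$-regular} if it is $\theta$-Lipschitz and $\sum_x|\nabla_xg|\le\theta$.

\begin{lemma}\label{lem:regular}
If $g$ is $\theta$-regular with $\theta\le1$, then $\log P_te^g$ is $\theta$-Lipschitz and $4\theta$-regular.
\end{lemma}

\begin{proof}
The basic coupling does not increase $\|h^\zeta-h^{\zeta'}\|$, which gives the first claim. For a corner $x$ of $\zeta$,
\[
\nabla_x\cT F(\zeta)=\sum_{y\ne x}\nabla_y\nabla_xF(\zeta)-\nabla_xF(\zeta)+\sum_{y\text{ created by }x}\nabla_yF(\zeta^x).
\]
Hence $\nabla_xP_tF(\zeta)$ is the expected sum of $\nabla_yF(\zeta_t)$ over the corners $y$ with root $x$. This gives $\sum_x|\nabla_xP_te^g|\le P_t\sum_x|\nabla_xe^g|\le2\theta P_te^g$. Finally, $|u|\le2|e^u-1|$ for $|u|\le1$.
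\end{proof}

\subsection{Last passage times}

A cell $v\in\Z^2$ has position $v_1-v_2$ and depth $(v_1+v_2)/2$. It is filled if its depth is at most $-h(v_1-v_2)$. Give the cells Exponential-$1$ weights which are periodic under $(N/2,-N/2)$ and otherwise independent. Let $T(u,v)$ be the last passage time. The cell $v$ is filled at time $\max_uT(u,v)$, the maximum being over the initially empty cells $u\le v$. The ancestry of a corner is a geodesic from its root.

Let $\mathsf g(v)=(\sqrt{v_1}+\sqrt{v_2})^2$ and $|v|=v_1+v_2$. For i.i.d.\ weights and $v_1/v_2$ in a compact subset of $(0,\infty)$, Theorem 2 of \cite{LR} gives
\begin{equation}\label{eq:LR}
\P(|T(0,v)-\mathsf g(v)|\ge s)\le Ce^{-cs^{3/2}n^{-1/2}}\qquad\text{if }|v|,s\le n .
\end{equation}
By monotonicity in $v$, the upper tail bound holds in all directions if $\mathsf g$ is replaced by $\mathsf g^+(v)=\max(\mathsf g(v),1.1|v|)$.

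Upper tail bounds carry over to periodic weights, for the maximum over any finite family of paths. Indeed, no path meets two cells of one periodicity class. Split one cell off its class, and condition on all other classes. The event that the maximum is at most $t$ then imposes separate upper bounds on the two weights, and is more likely when they coincide. Repeat this until all weights are independent.

\begin{lemma}\label{lem:LPP}
Let $|v_1-v_2|\le|v|/2$, $|v|\le n$ and $s\le c\min(n,N^2/n)$. For both periodic and i.i.d.\ weights, with probability at least $1-Cn^2e^{-cs^{3/2}n^{-1/2}}$, we have $|T(0,v)-\mathsf g(v)|\le s$, and all geodesics stay within $C\sqrt{sn}$ of the line $\R v$.
\end{lemma}

\begin{proof}
If $\lambda$ is the linear function tangent to $\mathsf g$ at $v$, then $\mathsf g^+(w)\le\lambda(w)-c\,\mathrm{dist}(w,\R v)^2/|w|$. By a union bound over the intermediate point, every path leaving the stated tube has weight at most $\mathsf g(v)-2s$, with the required probability, for both kinds of weights. The tube contains at most one cell of each class, so the two environments can be coupled to agree on it. Now apply \eqref{eq:LR}.
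\end{proof}

\begin{proposition}\label{pro:HL}
Let $t\le N^2$ and $s\le c\min(t,N^2/t)$. Suppose that $|h_0(x)-h_0(y)|\le t/100$ whenever $|x-y|\le t$. Put $W(z)=(t^2+z^2)/4t$ for $|z|\le t$ and $W(z)=|z|/2$ otherwise. With probability at least $1-N^Ce^{-cs^{3/2}t^{-1/2}}$,
\[
\Big|h_t(x)-\max_y\big(h_0(y)-W(x-y)\big)\Big|\le s\qquad\text{for all }x .
\]
On this event, $D_nh_t\le n^2/2t+4s$ for all $n$.
\end{proposition}

\begin{proof}
A vector with position $z\in[-t,t]$ has $\mathsf g=t$ exactly when its depth is $W(z)$. A maximizer $y$ satisfies $|x-y|\le t/5$. So by Lemma \ref{lem:LPP}, a cell at position $x$ which is deeper than the predicted depth by $s/2$ is empty at time $t$.

Now let $v$ be less deep than predicted by $s/2$, and let $u\le v$ be initially empty. Then $\mathsf g(v-u)\le t-s$. The assumption on $h_0$ also gives $|v-u|\le0.6t$. Hence $\mathsf g^+(v-u)\le t-s$, and a union bound over $u$ shows that $v$ is filled. The last claim follows from $W''\le1/2t$.
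\end{proof}

\subsection{Rare events at time $N^{3/2}$}

We show that events which are very unlikely under $\pi'$ are also very unlikely at time $N^{3/2}$. The reason is that $\zeta_t$ depends on $\zeta_0$ only through a few roots.

\begin{lemma}\label{lem:roots}
Let $b^8\le K\le\sqrt N$. From any initial state, the probability that more than $K$ roots have descendants at time $N^{3/2}$ is at most $2^{-\lfloor K/b^6\rfloor}$.
\end{lemma}

\begin{proof}
Let $t=b^6N^{3/2}/K$. By the Markov property, it suffices to show that at most $K$ roots survive until time $t$ with probability at least $\frac12$, from any state. As $t\gg N$, Proposition \ref{pro:HL} gives $h_t=h_0-t/4+O(N)$. So a corner $v$ and its root $u$ satisfy $|v-u|=t/2+O(N)$. Since $T(u,v)>t$, the upper tail bound shows that their positions differ by $o(t)$. By Lemma \ref{lem:LPP}, the geodesic between them has position $u_1-u_2+o(t)$ throughout.

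These geodesics all cross two lines $|w|=d$ and $|w|=d+2n$, where $n=\lfloor t/8\rfloor$. Cut both lines into segments of length $n^{2/3}$. Geodesics from distinct roots are disjoint, hence ordered, and the family is periodic. So those from one period use at most $CNn^{-2/3}$ pairs of segments.

Theorem 2 of \cite{BHS}, in the form for general directions given in Section 3 there, states the following for i.i.d.\ weights. For two such segments in a direction bounded away from the axes and $\ell_0<\ell<n^{0.01}$, the probability of $\ell$ disjoint geodesics between them is at most $e^{-c\ell^{1/4}}$. Lemma \ref{lem:LPP} with $s=bn^{1/3}$ confines all these geodesics to a strip of width $o(N)$, so the bound holds for periodic weights up to a negligible error. Taking $\ell=b^3$, at most $Cb^3Nn^{-2/3}\le K$ roots survive.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $h$ be an $(A,\delta)$-flat TASEP height function with $A\le\Lambda$, and let $S\subset\Z_N$ be non-empty. The set $\mathcal C_S$ of configurations having a height function $h'\le h$ with $h'=h$ on $S$ satisfies $\pi'(\mathcal C_S)\ge e^{-\Lambda(|S|+N\delta^2)}$.
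\end{lemma}

\begin{proof}
We may assume that $A$ is large and $\delta\le1$. Add at most $2N\delta^2$ points to $S$ so that all gaps have length at most $\delta^{-2}$. It suffices to show that on each gap, a simple random walk stays below $h$ and has the same endpoints with probability at least $e^{-\Lambda}$.

At distance $d$ from the ends of a gap, $h$ is at most $4A\sqrt d$ below its chord. Let $d_0=CA^2$. If the gap has length $n\le4d_0$, let the walk copy $h$. Otherwise, pin the walk $12A\sqrt d$ below the chord, up to rounding, at the distances $d=d_0,2d_0,4d_0,\ldots\le n/4$ from both ends. On the two outer pieces, let it take the lowest possible path. Each of these $O(\log N)$ requirements has probability at least $N^{-1}e^{-CA^2}$. On each other piece, of length $\ell$, the bridge stays within $A\sqrt\ell$ of its own chord with probability at least $\frac12$, and then it is below $h$.
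\end{proof}

\begin{proposition}\label{pro:rare}
Let $h^\zeta$ be $(A,\delta)$-flat with $A\le\Lambda$ and $\delta\ge N^{-1/2}$. Let $0\le F\le\sqrt N$ satisfy $\pi'(e^F)\le4$. Then for $\Lambda$ large enough and all $t\ge N^{3/2}$,
\[
\log P_te^{F/\Lambda}(\zeta)\le\Lambda N\delta^2 .
\]
\end{proposition}

\begin{proof}
Suppose that the set of roots surviving at time $t$ is $S$. Start instead from some $\zeta'\in\mathcal C_S$, with the same weights. Every cell that was filled at time $t$ is still filled, since $h'\le h$. Every corner cell at time $t$ is still empty, since its root cell is still initially empty. So the state at time $t$ is unchanged. Averaging over $\zeta'$ and using stationarity, for any set $E$,
\[
\P_\zeta(\zeta_t\in E,\text{ the surviving roots are }S)\le\pi'(E)/\pi'(\mathcal C_S).
\]
Summing over $|S|\le K$, Lemmas \ref{lem:roots} and \ref{lem:cone} give, for some power $\Lambda_1$ of $\log N$,
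\[
\P_\zeta(F(\zeta_t)>a)\le4e^{-a+\Lambda_1(K+N\delta^2)}+2^{-\lfloor K/b^6\rfloor}.
\]
For $4\Lambda_1b^8N\delta^2\le a\le\sqrt N$, take $K=a/4\Lambda_1$, and integrate over $a$.
\end{proof}

\section{The lattice gas as a Ginzburg--Landau field}\label{sec:GL}

We now observe the height function at $m$ points which move with the characteristic speed $v=j'(\rho)$. We add a small noise, chosen so that the observed increments are independent in equilibrium, up to the constraint that they sum to zero.

\subsection{Ginzburg--Landau fields}

A pair $(p,G)$ of functions on $\R$ is \textbf{admissible} if the following holds.
\begin{itemize}
\item $p(y)=(2\pi)^{-1/2}e^{-y^2/2-w(y)}$ is a probability density with mean $0$ and variance $1$.
\item $w$ and $G$ are smooth and compactly supported, with $|w^{(i)}|\le C_ib^{-30}$ and $|G^{(i)}|\le C_i$.
\item $\int y^iGp\,dy=0$ for $i=0,1,2$.
\end{itemize}
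We call $\int y^3Gp\,dy$ the \textbf{curvature} of the pair. For $\phi\in\R^{\Z_m}$, write $y_i=\phi_i-\phi_{i-1}$. Let $\nu$ be the probability density proportional to $\prod_ip(y_i)$ on the space of fields modulo constants. Let $\partial_i=\partial/\partial\phi_i$, let $\partial_i^*F=-\nu^{-1}\partial_i(\nu F)$, and put $I_\nu(f)=\nu(|\nabla\sqrt f|^2)$. The \textbf{drift} $B_i=B(y_i,y_{i+1})$ is the bounded solution of
\[
\partial_i^*B_i=G(y_i)-G(y_{i+1}).
\]
It exists because the right side is odd in $y_i-y_{i+1}$. It is divergence free, that is, $\sum_i\partial_i^*B_i=0$.

For the lattice gas, let $\sigma=\sqrt{\chi R}$ and $\hat G=\hat\Theta-\hat\Theta(0)+j(\rho)\lambda+v\psi$. By \eqref{eq:onsager},
\[
\hat G=-j''(\rho)\chi^2\lambda^3/6+O(\lambda^4).
\]
For $|y|\le b^2$, set $p(y)=\sigma\la1\ra_R(\sigma y)$ and $G(y)p(y)=\sigma\la\hat G\ra_R(\sigma y)$, and cut $w$ and $G$ off smoothly beyond this range. The moment conditions then hold up to negligible errors, which we remove by adding negligible multiples of fixed bump functions. By \eqref{eq:saddle}, this gives an admissible pair with curvature
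\begin{equation}\label{eq:curv}
-j''(\rho)\chi^{1/2}R^{-3/2}.
\end{equation}

\subsection{Construction of the coupling}

Let $x\in\R$ and $q\in\Z$ satisfy $|x-L-q|<1$. We call $[q,q+2L]$ a \textbf{window}. For $\phi\in\R$, write $\xi=\sigma\phi-h(q)$ and $\xi'=h(q+2L)-\sigma\phi$, and define
\[
k_{x,q}(\phi)=\sigma\,\omega\Big(\frac\xi{L^{3/5}}\Big)^2\omega\Big(\frac{\xi'}{L^{3/5}}\Big)^2\,
\frac{\la\mathsf r(\alpha_q)\ra_{x-q}(\xi)\,\la\mathsf l(\alpha_{q+2L})\ra_{q+2L-x}(\xi')}{Z_{2L}^{\alpha_q\alpha_{q+2L}}(\xi+\xi')} .
\]
This depends on $\eta$ and $h$, and is non-negative by \eqref{eq:saddle}. Let $k_x=\sum_q(1-|x-L-q|)_+k_{x,q}$. An \textbf{error kernel} is a function which vanishes unless $|\xi|,|\xi'|\le L^{3/5}+C$ and is bounded by $\exp((\xi+\xi')^2/4\chi L-b^5)$. Error kernels are negligible on $\cG_4$.

\begin{lemma}\label{lem:kernel}
We have $\int k_x\le2$, and $\int k_x=1+\negl$ on $\cG_4$. There are functions $A,A'$ bounded by $\Lambda$, depending only on $\phi$ and on $\eta,h$ within bounded distance of the window, such that
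\[
(\cL+v\partial_x)k_x=-\partial_\phi(Ak_x)+\mathsf e,\qquad\partial_\phi k_x=A'k_x+\mathsf e',
\]
where $\mathsf e$, $\mathsf e'$ and $(\mathsf e')^2/k_x$ are error kernels.
\end{lemma}

\begin{proof}
Let $\gamma$ be the Gaussian density in $\phi$ proportional to $e^{-(\xi-\xi')^2/4\chi L}$. By \eqref{eq:saddle}, $k_x$ equals $(1+o(1))\gamma$ apart from the cutoffs. With $D=(\cL+v\partial_x)k_x$, the functions $|D|$, $|\partial_\phi k_x|$ and $(\partial_\phi k_x)^2/k_x$ are all at most $\Lambda\gamma$. Where $\max(|\xi|,|\xi'|)\ge L^{0.55}/2$, the function $\Lambda\gamma$ obeys the bound for error kernels, since $L^{0.1}=b^6$.

If $|\xi+\xi'|\le3L^{0.55}$, then \eqref{eq:fourier} gives $\int k_x=1+O(e^{-cL^{1/5}})$ and $\int D=O(e^{-cL^{1/5}})$. Let $\omega_*=\omega(\xi/L^{0.55})\omega(\xi'/L^{0.55})$. On its support, $|\int_{-\infty}^\phi D|\le\Lambda\gamma$. So we can take $A=-\omega_*k_x^{-1}\int_{-\infty}^\phi D$ and $A'=\omega_*\partial_\phi\log k_x$.
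\end{proof}

At time $t$ we use the points $x_i=vt+iR$, and write $k_i,A_i,A_i'$ for the corresponding functions of $\phi_i$. Let $\Pi$ be the measure
\[
\pi(\eta)\prod_i(1-|x_i-L-q_i|)_+\,k_{x_i,q_i}(\phi_i)\,d\phi_i ,
\]
where $(h,\sigma\phi)$ is taken modulo a common integer shift. Then $\phi$ consists of its increments and an \textbf{offset} $\sigma\phi_0\in\R/\Z$. We extend $\nu$ by an independent uniform offset. For a function $F$, let $\bar F$ be the density with respect to $\nu$ of the $\phi$-marginal of $F\,\Pi$. For a function $\Psi$ of $\phi$, let $k\Psi=\int\Psi\prod_ik_i\,d\phi$. Finally, let $J_i=[x_{i-2},x_{i+2}]$ and $\cU=\{\max_i|y_i|\le b^2/2\}$.

\begin{lemma}\label{lem:decouple}
On $\cU$, we have $\bar1=1+\negl$. If one factor $k_i$ is replaced by an error kernel, the density is negligible instead. Moreover,
\[
A_i=B_i-j(\rho)/\sigma+C_i+\negl,\qquad A_i'=\partial_i\log\nu+C_i'+\negl,
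\]
where $|C_i|,|C_i'|\le\Lambda$, and $\overline{C_iF}=\overline{C_i'F}=0$ whenever $F$ depends only on $\eta$ outside $J_i$.
\end{lemma}

\begin{proof}
Fix $\phi$ with $\max|y_i|\le b^2$, and fix the $q_i$. Summing over the interior of a window cancels the denominator of $k_{x_i,q_i}$. What remains is a product over the \textbf{segments} between consecutive windows. So given $\phi$ and $q$, the segments are independent, and each window is filled independently given its ends.

By \eqref{eq:fourier} and $\mathsf l\cdot\mathsf r=1$, the $i$-th segment has total weight $\sigma\la1\ra_{x_i-x_{i-1}}(\sigma y_i)$. The error is $O(e^{-cL^{1/5}})$, also after differentiating in $\phi$ or $x_i$. Since $p(y_i)\ge e^{-b^4}$, this error is relatively negligible, and so is the contribution of an error kernel. The normalizing constants agree up to a negligible error, because both $\Pi$ and $\nu$ give mass $1+\negl$ to $\cU$. This proves the first two claims.

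Let $C_i$ and $C_i'$ be $A_i$ and $A_i'$ minus their conditional expectations given $\phi$ and $(q_l)_{l\ne i}$. The last claim follows from the independence above, and the formula for $A_i'$ follows from Lemma \ref{lem:kernel}.

Let $\tilde B_i$ be the conditional expectation of $A_i$. To identify it, replace $k_i$ by $(\cL+v\partial_x)k_i$ in the total weight. By \eqref{eq:onsager}, the term $\cL$ amounts to inserting $\Theta$ in the middle of the $i$-th segment, minus the same in the next segment. The term $v\partial_x$ multiplies the symbols of these two segments by $v\psi$ and $-v\psi$. Since $\la\lambda\ra_R=-\la1\ra_R'$, Lemma \ref{lem:kernel} shows that, up to negligible errors, $\tilde B_i+j(\rho)/\sigma$ solves the equation defining $B_i$ for $|y_i|,|y_{i+1}|\le b^2$. Both solutions are bounded by $\Lambda$. Start in $\cU$, and integrate in the direction of increasing $|y_i-y_{i+1}|$ until $|y_i|$ or $|y_{i+1}|$ reaches $b^2$. There $\nu$ has dropped by a factor $e^{-cb^4}$, so the two solutions differ by a negligible amount.
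\end{proof}

\subsection{The dynamics of the field}

Under this coupling, the lattice gas moves the field along the drift $B$, up to an error controlled by $I$.

\begin{proposition}\label{pro:forward}
Let $\mu=f\pi$ have mass at most one and be supported on $\cG_3$. Then $\bar f$ is supported on $\{\max|y_i|\le Cb\}$, and
\begin{equation}\label{eq:static}
I_\nu(\bar f)+\Pi\big((\sqrt f-\sqrt{\bar f})^2\big)\le\Lambda I(\mu)+\negl .
\end{equation}
For every function $\Psi$ of the increments with $|\Psi|,|\nabla\Psi|\le N^3$,
\[
\big|\mu\big((\cL+\partial_t)k\Psi\big)-\nu(\bar f\,B\cdot\nabla\Psi)\big|\le\Lambda\sqrt{I(\mu)\,\nu(\bar f|\nabla\Psi|^2)}+\negl .
\]
\end{proposition}

\begin{proof}
Let $\Delta_i=\sqrt f-E_{J_i}\sqrt f$. In $\overline{C_if}$ we may subtract $(E_{J_i}\sqrt f)^2$ from $f$, which leaves at most $2\sqrt f|\Delta_i|+\Delta_i^2$. Also $|\overline{C_if}|\le\Lambda\bar f$. Hence $|\overline{C_if}|^2\le\Lambda\bar f\,\overline{\Delta_i^2}$. By Lemma \ref{lem:fisher}(iii),
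\[
\sum_i\nu\big(|\overline{C_if}|^2/\bar f\big)\le\Lambda I(\mu),
\]
and the same holds for $C_i'$. Since $\partial_i\bar f=\overline{C_i'f}$ up to the errors in Lemmas \ref{lem:kernel} and \ref{lem:decouple}, this bounds $I_\nu(\bar f)$.

A transition affects at most one $k_i$. So $\mu((\cL+\partial_t)k\Psi)=\sum_i\nu(\overline{A_if}\,\partial_i\Psi)+\negl$. The constant $j(\rho)/\sigma$ drops out because $\sum_i\partial_i\Psi=0$, and the Cauchy--Schwarz inequality gives the last claim.

Finally, given $\phi\in\cU$, the law of $q$ is a product measure up to a factor $1+\negl$. Thus $\eta$ can be generated from independent inputs: the $q_i$, and one random variable for each segment and each window. Each input affects only some $J_i$. The Efron--Stein inequality bounds the mean conditional variance of $\sqrt f$ by $C\sum_i\pi(\Delta_i^2)$. This completes the proof of \eqref{eq:static}.
\end{proof}

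We also apply the construction to the TASEP at density $\frac12$ on $N'=mR'$ sites, where $R'=2\lceil R/2\rceil$. Here $v=0$, the $q_i$ are deterministic, and there are no words $\alpha_x$. The scale is $\sigma'=\sqrt{R'}/2$, and the curvature is $(R')^{-3/2}$. We need this coupling in the reverse direction.

\begin{proposition}\label{pro:backward}
For the TASEP and $|g|\le N^2$, we have on $\cU$
\[
\sum_i|\partial_i\bar g|\le\Lambda\sum_x\overline{|\nabla_xg|}+\negl,\qquad|\nabla\bar g|^2\le\Lambda\,\overline{\Gamma g}+\negl .
\]
If $f\ge0$ is a function of the increments supported in $\cU$, with $\nu(f)\le2$ and $I_\nu(f)\le N^2$, then
\[
\big|\nu\big(f\,(\overline{\cT g}-B\cdot\nabla\bar g)\big)\big|\le\Lambda\sqrt{I_\nu(f)\,\nu(f\,\overline{\Gamma g})}+\negl .
\]
\end{proposition}

\begin{proof}
We claim that for $C_i$, and likewise for $C_i'$,
\begin{equation}\label{eq:L1}
|\overline{C_ig}|\le\Lambda\sum_{x\in J_i}\overline{|\nabla_xg|}.
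\end{equation}
Condition on $\phi$ and on the heights outside the two segments and three windows around $x_i$. Then $C_i$ has mean zero, so it suffices to prove the inequality $\E|g-\E g|\le\Lambda\sum_{x\in J_i}\E|\nabla_xg|$ for the conditional law.

Call the set of configurations with given heights at the four ends of the two segments a fiber. On a fiber, the law is uniform and invariant under permutations within the five pieces. Writing a random permutation as a product of adjacent transpositions gives the inequality on each fiber. Two neighboring fibers are joined by a single jump on a positive fraction of each. So the difference of their means obeys the same bound. By \eqref{eq:saddle} and $R\ge L^3$, the law of the four heights is within a constant factor of a product of unimodal laws on at most $L$ points. Moving each height monotonically to its mode proves \eqref{eq:L1}. The first two claims follow from $\partial_i\bar g=\overline{C_i'g}+\negl$.

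Now apply Lemmas \ref{lem:kernel} and \ref{lem:decouple} to the reversed process $\cT^*$, whose drift is $-B$. This gives
\[
\nu(f\,\overline{\cT g})=\pi'(g\,\cT^*kf)=\sum_i\nu\big(\partial_if\,(\overline{C_ig}-B_i\bar g)\big)+\negl .
\]
Integrate the last term by parts, and use \eqref{eq:L1} for the other.
\end{proof}

\section{Transport between Ginzburg--Landau fields}\label{sec:transport}

The next result says that, for our purposes, only the curvature of an admissible pair matters. Let $d(\phi)$ be the least $\delta\ge m^{-1/2}$ such that $\phi$ is $(b^{3/2},\delta)$-flat. All functions $f,g$ in this section depend only on the increments.

\begin{proposition}\label{pro:transport}
Let two admissible pairs have the same curvature, with measures $\nu_0,\nu_1$ and drifts $B^0,B^1$. There is a diffeomorphism $\cM$ of $\R^m$ which commutes with adding constants, maps $\nu_0$ to $\nu_1$, and has the following properties.
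\begin{enumerate}
\item[(i)] $D\cM$ and its inverse have norm at most $2$ on $\ell^2$ and on $\ell^\infty$.
\item[(ii)] Let $\phi$ be $(A,\delta)$-flat with $A\ge1$, and let $a_n=A\sqrt n+\delta n$. The increments of $\cM\phi-\phi$ over $n\le m$ steps are at most $b^{-5}\min(a_n,a_n^2/n)$.
\item[(iii)] Let $\mu=f\nu_0$ with $f$ Lipschitz and compactly supported, and let $\mu'$ be its image under $\cM$. If $\sum_i|\partial_ig|\le\theta$ on the support of $\mu'$, then
\[
\big|\mu\big(B^0\cdot\nabla(g\circ\cM)\big)-\mu'(B^1\cdot\nabla g)\big|\le\Lambda\sqrt{I_{\nu_0}(f)\,\mu'(|\nabla g|^2)}+\Lambda\theta\,\mu(d^3).
\]
\end{enumerate}
\end{proposition}

For the proof, interpolate $p$ and $Gp$ linearly with a parameter $s\in[0,1]$. This gives admissible pairs with constant curvature, with measures $\nu_s$. We write $\epsilon=b^{-30}$.

\subsection{Estimates on one scale}

For i.i.d.\ variables $y_1,\dots,y_\ell$ with density $p$, let $q_\ell$ be the density of their mean. Let $[F]_\ell(u)$ be the conditional expectation of $F(y_1)$ given that the mean is $u$. Consider two adjacent blocks of length $\ell$ with slopes $u+z$ and $u-z$, and put
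\[
U(u,z)=-\ell^{-1}\log\big(q_\ell(u+z)q_\ell(u-z)\big),\qquad\varrho=\min(1,\ell^{-1/2}+|u|+|z|).
\]
Subscripts $u,z,s$ denote derivatives. For a function $F(u,z)$, let $\mathsf SF$ be the solution $\Psi$ of polynomial growth of
\[
U_z\Psi-\ell^{-1}\Psi_z=F-\E[F\mid u].
\]
The left side is $\partial^*\Psi$ with respect to the height between the two blocks. Define
\[
\alpha=-\mathsf SU_u,\qquad\beta=-\mathsf SU_s,\qquad B^{(\ell)}=\mathsf S\big([G]_\ell(u+z)-[G]_\ell(u-z)\big).
\]
By the continuity equation, if $s$ increases at unit speed and $u$ moves at speed $\dot u$, then the motion $\dot z=\alpha\dot u+\beta$ keeps the conditional quantile of $z$ fixed.

\begin{lemma}\label{lem:scale}
Let $\partial$ stand for $\partial_u$ or $\partial_z$. Uniformly in $\ell,u,z,s$,
\begin{gather*}
|\alpha|+|\partial\alpha|\le C\epsilon,\qquad|\beta|\le C\epsilon\varrho^2,\qquad|\partial\beta|\le C\epsilon\varrho,\\
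|B^{(\ell)}|\le C\varrho^2,\qquad|\partial B^{(\ell)}|\le C\varrho,\qquad|\partial_sB^{(\ell)}|\le C\varrho^3 .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Step 1.} The derivatives of $[F]_\ell$ in $(u,s)$ up to order $i$ are bounded by $C_i\|F\|_{C^i}$. To see this, tilt $p$ to have mean $u$, and center it. The resulting density $\tilde p$ and all its derivatives in $(y,u,s)$ have uniform Gaussian bounds. So its Fourier transform $\varphi$ satisfies $|\varphi(t)|\le(1+ct^2)^{-1}$, and the derivatives of $\varphi$ in $(u,s)$ are $O(t^2)$ and decay rapidly. If $\varphi_F$ is the Fourier transform of $F(u+\cdot)\tilde p$, then
\[
[F]_\ell(u)=\frac{\int\varphi_F(t/\sqrt\ell)\,\varphi(t/\sqrt\ell)^{\ell-1}\,dt}{\int\varphi(t/\sqrt\ell)^\ell\,dt}.
\]
We may differentiate under both integrals with uniform bounds. The denominator is bounded below, being a multiple of a log-concave density of bounded variance at its mean. Now
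\[
-\ell^{-1}\partial_u\log q_\ell=u+[w']_\ell,\qquad-\ell^{-1}\partial_s\log q_\ell=[w_s]_\ell .
\]
Hence all derivatives of $U-u^2-z^2$ are $O(\epsilon)$.

\emph{Step 2.} Suppose that the derivatives of $F(u)$ up to order $n$ are bounded by $M$, and that $|\int Fu^iq_\ell\,du|\le M\ell^{-(n+i)/2}$ for $i<n$. The Taylor polynomial of $F$ of degree $n-1$ then satisfies the same moment bounds. The moment matrix of $\sqrt\ell u$ is uniformly non-degenerate, so $|F^{(i)}(0)|\le CM\ell^{-(n-i)/2}$. Therefore $|F^{(i)}(u\pm z)|\le CM\varrho^{n-i}$.

This applies with $n=3$ to $[G]_\ell$. It applies with $n=3$ and $M=C\epsilon$ to $[w_s]_\ell$, since the mass, mean and variance of $p$ do not depend on $s$. Since the curvature is constant, $\int[G]_\ell u^iq_\ell\,du$ does not depend on $s$ for $i\le3$. Thus
\[
\int\partial_s[G]_\ell\,u^iq_\ell\,du=\ell\int[G]_\ell[w_s]_\ell\,u^iq_\ell\,du=O(\ell^{-2-i/2}),
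\]
and the bound applies with $n=4$ to $\partial_s[G]_\ell$.

\emph{Step 3.} Let $\mathcal H=-\ell^{-1}\partial_z^2+U_z\partial_z+U_{zz}$. Differentiating the equation for $\Psi=\mathsf SF$ gives, for $\tau\in\{u,s\}$,
\[
\mathcal H\Psi=F_z,\qquad(\mathcal H+U_{zz})\Psi_z=F_{zz}-U_{zzz}\Psi,\qquad\mathcal H\Psi_\tau=F_{z\tau}-U_{z\tau}\Psi_z-U_{zz\tau}\Psi .
\]
We have $U_{zz}\ge1$ and $zU_z\ge0$. So $\mathcal H\omega_0\ge\omega_0/2$ for $\omega_0=1$ and for $\omega_0=(C/\ell+u^2+z^2)^{i/2}$. By the maximum principle, a right side of order $\varrho^i$ in these equations gives a solution of order $\varrho^i$. Inserting the bounds of Steps 1 and 2 proves the lemma.
\end{proof}

\subsection{Construction of the transport}

Fix a shift $a\in\Z_m$. For a \textbf{level} $\ell\in\{1,2,4,\dots,m/2\}$, let $\mathbb G_\ell=a+\ell\Z$. Let $\delta_\ell$ be $\ell^{-1/2}$ plus the largest absolute slope of $\phi$ between neighboring points of $\mathbb G_\ell$. It decreases in $\ell$. We define a vector field $V^a$ recursively. Set $V^a_a=0$, and for $x\in\mathbb G_\ell\setminus\mathbb G_{2\ell}$,
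\begin{equation}\label{eq:V}
V^a_x=\frac{1-\alpha}2V^a_{x-\ell}+\frac{1+\alpha}2V^a_{x+\ell}+\ell\beta .
\end{equation}
This is the motion $\dot z=\alpha\dot u+\beta$ for the two blocks adjacent to $x$. Its flow preserves all conditional quantiles, and so carries $\nu_s$ along the interpolation.

The slopes of the two halves of a block change at the rates $(1\pm\alpha)\dot u\pm\beta$. By Lemma \ref{lem:scale}, every slope at level $\ell$ therefore changes at rate at most
\begin{equation}\label{eq:rate}
C\epsilon\log N\,\min(1,\delta_\ell^2).
\end{equation}
Differentiating \eqref{eq:V}, in which the first two terms form a convex combination, gives for $x\in\mathbb G_\ell$
\begin{equation}\label{eq:DV}
|\partial_yV^a_x|\le C\epsilon\log N\sum_{\ell'\ge\ell}\min(1,\delta_{\ell'})\,1\{y\in\mathbb G_{\ell'},\ |x-y|\le2\ell'\}.
\end{equation}

Let $V$ be the average of $V^a$ over all shifts, let $\cM_s$ be its flow, and let $\cM=\cM_1$. The continuity equation is linear, so $\cM_s$ maps $\nu_0$ to $\nu_s$.

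\begin{proof}[Proof of Proposition \ref{pro:transport}]
A given point lies in $\mathbb G_{\ell'}$ for a fraction $1/\ell'$ of the shifts. By \eqref{eq:DV}, the absolute row and column sums of $DV$ are therefore at most $C\epsilon\log^2N$. This gives (i). For (ii), split an interval into dyadic blocks and apply \eqref{eq:rate}. As long as $\cM_s\phi$ is $(2A,2\delta)$-flat, its increments over $n$ steps change at rate at most $C\epsilon\log^2N\min(a_n,a_n^2/n)$. So it stays flat, and (ii) follows. Both statements hold for every $\cM_s$.

For (iii), let $f_s=f\circ\cM_s^{-1}$ and $g_s=g\circ\cM\circ\cM_s^{-1}$. Then
\[
\frac d{ds}\nu_s(f_s\,B\cdot\nabla g_s)=\nu_s(f_s\,W\cdot\nabla g_s),\qquad W=\partial_sB+V\cdot\nabla B-B\cdot\nabla V .
\]
We bound the right side for fixed $s$, and drop $s$ from the notation. For a fixed shift and $x\in\mathbb G_\ell$, let $B_x^{(\ell)}$ be $B^{(\ell)}$ evaluated on the two blocks adjacent to $x$. On the heights in $\mathbb G_\ell$, define the vector field
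\[
W^{(\ell)}=\partial_sB^{(\ell)}+V^a\cdot\nabla B^{(\ell)}-B^{(\ell)}\cdot\nabla V^a .
\]
Then $W$ is the average of $W^{(1)}$ over the shifts. By Lemma \ref{lem:scale}, \eqref{eq:rate} and \eqref{eq:DV},
\begin{equation}\label{eq:W}
|W^{(\ell)}_x|\le\Lambda\delta_\ell^3 .
\end{equation}

The field $B^{(\ell)}$ is divergence free. For $x\in\mathbb G_{2\ell}$, the conditional expectation of $B_x^{(\ell)}$ given the heights in $\mathbb G_{2\ell}$ is $B_x^{(2\ell)}$, since it solves the same equation. The field $W^{(\ell)}$ is the derivative of the pull-back of $B^{(\ell)}$ under the flow of $V^a$. This flow carries the measures along, and moves the heights in each $\mathbb G_\ell$ autonomously. So the fields $W^{(\ell)}$ inherit both properties.

We \textbf{lift} a vector field on some of the heights to all heights by \eqref{eq:V} without the term $\ell\beta$. The lift differentiates with all remaining conditional quantiles held fixed, and does not increase the supremum norm. We will estimate $Y=W^{(\ell)}-W^{(2\ell)}$, with both fields lifted.

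\emph{Adding one point.} Let $Z$ be a divergence free field on the heights in a set $S\cup\{x\}$. For $y\in S$, let $Z'_y$ be the conditional expectation of $Z_y$ given the heights in $S$, and let $M_y$ solve $\partial_x^*M_y=Z_y-Z'_y$. Consider the field with components $\partial_x^*M_y$ for $y\in S$ and $-\sum_y\partial_y^*M_y$ at $x$. It is divergence free, and it agrees with $Z$ minus the lift of $Z'$ except possibly at $x$. Since $\partial_x^*$ is injective, the two fields coincide. Integration by parts gives
\begin{equation}\label{eq:stream}
\nu\big(F\,(Z-Z')\cdot\nabla g\big)=\sum_{y\in S}\nu\big(M_y\,(\partial_xF\,\partial_yg-\partial_yF\,\partial_xg)\big).
\end{equation}
The remaining quantiles are independent of the heights in $S\cup\{x\}$. So \eqref{eq:stream} also holds for functions of all heights, if all fields and derivatives are lifted.

\emph{Adding one level.} Add the points $x\in\mathbb G_\ell\setminus\mathbb G_{2\ell}$ one at a time, and apply \eqref{eq:stream} to the corresponding conditional expectations of $W^{(\ell)}$. The law of $\phi_x$ given its neighbors is uniformly log-concave on the scale $\sqrt\ell$. So \eqref{eq:W} gives $|M_y|\le\Lambda\sqrt\ell\,\delta_\ell^3$. By \eqref{eq:DV}, $W_y^{(\ell)}$ does not depend on $\phi_x$, and hence $M_y=0$, unless $\mathrm{dist}(x,\mathbb G_{\ell'})\le\ell$ and $|x-y|\le3\ell'$ for some level $\ell'\ge\ell$. The lift of $\partial_y$ has coefficients in $[0,1]$, supported within $2\ell$ of $y$. Therefore
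\begin{equation}\label{eq:level}
|\nu(F\,Y\cdot\nabla g)|\le\Lambda\sum_{(i,i')\in\mathcal P_\ell}\nu\big(\sqrt\ell\,\delta_\ell^3\,|\partial_iF|\,|\partial_{i'}g|\big).
\end{equation}
Here $(i,i')\in\mathcal P_\ell$ if, for some level $\ell'\ge\ell$, we have $|i-i'|\le7\ell'$ and one of $i,i'$ is within $3\ell$ of $\mathbb G_{\ell'}$. Averaged over the shifts, the indicator of $\mathcal P_\ell$ has row and column sums at most $C\ell\log N$.

\emph{Conclusion.} Let $\omega_\ell=\omega(\sqrt\ell\,\delta_\ell/2b^2)$, and apply \eqref{eq:level} to $F=\omega_\ell f$. On the support of $\omega_\ell$, we have $\sqrt\ell\,\delta_\ell^3\le\Lambda/\ell$. Neither $f$ nor $g$ depends on the shift. So after averaging, the terms with $\omega_\ell\partial_if$ contribute at most $\Lambda\sqrt{I_\nu(f)\nu(f|\nabla g|^2)}$.

Since $\sum_i|\partial_i\omega_\ell|\le C\ell^{-1/2}$, the terms with $f\partial_i\omega_\ell$ contribute at most
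\[
\Lambda\theta\,\nu\big(f\delta_\ell^3\,1\{\sqrt\ell\,\delta_\ell\ge b^2\}\big).
\]
By \eqref{eq:W}, so does $\nu((1-\omega_\ell)f\,Y\cdot\nabla g)$. The top level $W^{(m/2)}$ contributes at most $\Lambda\theta\,\nu(f\delta_{m/2}^3)$. By (ii), $\delta_\ell(\cM_s\phi)\le3b^{3/2}\ell^{-1/2}+2d(\phi)$, so all these terms are at most $\Lambda\theta\mu(d^3)$. Sum over the levels, use (i) to return to $s=0$ and $s=1$, and integrate over $s$.
\end{proof}

\section{Upper bounds on the mixing times}\label{sec:upper}

Let $\nu$ be the measure of the lattice gas from Section \ref{sec:GL}, and let
\[
\kappa=-j''(\rho)\chi^{1/2}(R'/R)^{3/2}>0 .
\]
By \eqref{eq:curv}, the TASEP on $N'$ sites run at speed $\kappa$ has the same curvature as the lattice gas. Let $\cM$ be the map of Proposition \ref{pro:transport} between the two. Let $\Phi_t(\eta)$ be the function on $\Z_{N'}$ which takes the values $\sigma'\cM\big((h(x_i)/\sigma)_i\big)$ at the points $iR'$ and is linear in between. It is close to the rescaled height function $\hat h(x)=(\sigma'/\sigma)\,h(vt+xN/N')$. Indeed, Proposition \ref{pro:transport}(ii) shows that, with $\delta=\delta(\eta)$,
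\begin{equation}\label{eq:distort}
\begin{gathered}
\text{the increments of }\Phi_t(\eta)-\hat h\text{ over distance }n\text{ are at most }b^{-4}(b\sqrt n+\delta n)+CR,\\
\text{and }\|\Phi_t(\eta)-\hat h\|\le\Lambda N\delta^2 .
\end{gathered}
\end{equation}

\subsection{Comparison with the TASEP}

For a function $F$ of real height functions on $\Z_{N'}$, let $F^+(\phi)$ be the maximum of $F$ over $\|\phi'-\phi\|\le bR$.

\begin{proposition}\label{pro:compare}
Let $0\le F\le N$ be $\theta$-Lipschitz with $\theta\le\frac16$, and let $t$ and $s\le N^2$ be integers. For $\eta\in\cB$, put $F^{[s]}(\eta)=\sup F$. For $\eta\notin\cB$, put
\[
F^{[s]}(\eta)=\max\big\{\log P_{\kappa s}e^{F^+}(\zeta)\colon\|h^\zeta-\Phi_t(\eta)\|\le bR\big\}.
\]
Then for every initial law,
\[
\mu_{t+s}(F\circ\Phi_{t+s})\le\mu_t(F^{[s]})+\Lambda\sum_{n=t}^{t+s}\big(I_n+\mu_n(\cB)+\theta X_n\big)+\negl .
\]
\end{proposition}

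\begin{proof}
For a function $g$ of the TASEP and $\eta\in\cG_4$, let $K_ug(\eta)=k(\bar g\circ\cM)(\eta)$. Here $k$ is taken at time $u$, and $\bar g$ is averaged over the offset. Then $K_u(\eta,\cdot)$ is a positive measure of mass $1+\negl$, supported on $\|h^\zeta-\Phi_u(\eta)\|\le CR$.

Let $\mu$ have mass at most one and be supported on $\cG_3$, and let $g$ be $\theta'$-regular with $|g|\le N$. Let $\hat\delta(\eta)$ be the least $\delta\ge N^{-1/2}$ such that $h$ is $(3b,\delta)$-flat. Combining Propositions \ref{pro:forward}, \ref{pro:transport} and \ref{pro:backward} gives
\begin{equation}\label{eq:core}
\big|\mu\big((\cL+\partial_u)K_ug-\kappa K_u\cT g\big)\big|\le\Lambda\sqrt{I(\mu)\,\mu(K_u\Gamma g)}+\Lambda\theta'\mu(\hat\delta^3)+\negl .
\end{equation}

We first regularize $F$. Let $F_1$ be its maximum over balls of radius $bR/2$, and let $g(\zeta)=\E F_1(h^\zeta+\xi)$, where the $\xi_x$ are independent with density $\frac12e^{-|y|}$. Then $|\nabla_xg|\le e\,\E|\partial_xF_1(h^\zeta+\xi)|$, so $g$ is $6\theta$-regular. Up to negligible errors, $g\le F^+$, and $K_ug\ge F\circ\Phi_u$ on $\cG_4$.

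Put $g_u=\log P_{\kappa(t+s-u)}e^g$. By Lemma \ref{lem:regular}, it is $1$-Lipschitz and $24\theta$-regular. In particular, $|\partial_ug_u|\le C$, and
\[
-\partial_ug_u=\kappa\sum_x(e^{\nabla_xg_u}-1)\ge\kappa\cT g_u+\tfrac\kappa3\Gamma g_u .
\]
Extend $g_u$ to real height functions $\phi$ by $\min_\zeta(g_u(\zeta)+\|h^\zeta-\phi\|)$, truncated at $\sup F$. Let $\Psi_u=K_ug_u$ on $\cG_4$ and $\Psi_u=g_u\circ\Phi_u$ elsewhere. It remains to show that
\begin{equation}\label{eq:step}
\mu_{n+1}(\Psi_{n+1})-\mu_n(\Psi_n)\le\Lambda\big(I_n+\mu_n(\cB)+\theta X_n\big)+\negl .
\end{equation}

Split $\mu_n$ into its restrictions to $\cB$ and to $\cB^c$, and evolve both for unit time. We have $|\Psi_u-g_u\circ\Phi_u|\le\Lambda$ everywhere, and $\cM$ is Lipschitz. So the first part contributes at most $\Lambda\mu_n(\cB)$.

Let $\mu'_u$ be the evolution of the second part. It has negligible mass outside $\cG_3$, and $\mu'_u(\hat\delta^3)\le X_n+\negl$. By Lemma \ref{lem:fisher}, $I(\mu'_u)\le C(I_n+\mu_n(\cB))$. By \eqref{eq:core},
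\[
\frac d{du}\mu'_u(\Psi_u)\le\Lambda\sqrt{I(\mu'_u)\,\mu'_u(K_u\Gamma g_u)}-\frac\kappa3\mu'_u(K_u\Gamma g_u)+\Lambda\theta X_n+\negl ,
\]
where the integrals of $K_u\Gamma g_u$ are over $\cG_3$. The first two terms sum to at most $\Lambda I(\mu'_u)$. This proves \eqref{eq:step}.
\end{proof}

To use this bound, we need to control $X_n$. Let $T=\lceil N^{3/2}\log N\rceil$ and $\Delta_t=H_{t-bT}-H_t$. The proof of the next result is deferred to Section \ref{sec:flat}.

\begin{proposition}\label{pro:flat}
For every initial law and every integer $t\ge bT$,
\[
\sum_{n=t-2T}^t\big(I_n+\mu_n(\cB)\big)\le\Lambda\Delta_t+\negl,\qquad\sum_{n=t-2T}^tX_n\le\Lambda(1+\Delta_t).
\]
\end{proposition}

\subsection{Decay of the entropy}

A law with small entropy production can be told apart from equilibrium by a Lipschitz function.

\begin{lemma}\label{lem:witness}
Let $\mu=f\pi$ be a probability measure, $X=X(\mu)$ and $\mathcal I=N^{3/2}(I(\mu)+\mu(\cB))$. Fix any $t$.
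\begin{enumerate}
\item[(i)] $H(\mu)\le\Lambda(N^{1/4}+\mathcal I+N^{3/2}X)$.
\item[(ii)] If $\log f\le\Lambda N^{1/4}$, there is a $1$-Lipschitz function $0\le F\le\sqrt N$ with $\pi'(e^F)\le4$ and
\[
H(\mu)\le\Lambda\big(\mu(F\circ\Phi_t)+\mathcal I+N^{3/2}X\big).
\]
\item[(iii)] There is an $N^{-1/4}$-Lipschitz function $0\le F\le1$ with
\[
\TV{\mu-\pi}\le\mu(F\circ\Phi_t)-\pi'(F)+\Lambda\big(\sqrt{\mathcal I}+N^{5/4}X\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Negligible errors are absorbed by $X\ge N^{-3/2}$. Apply Proposition \ref{pro:forward} to $f_1=f1_{\cB^c}$, using Lemma \ref{lem:fisher}(ii). Let $f_2$ be the average of $\bar f_1$ over the offset. Distinguishing whether $f_1\le2\bar f_1$, and using $\log f\le CN$, we have
\[
f_1\log f_1\le2\bar f_1\log_+\bar f_1+f_1+CN\big(\sqrt{f_1}-\sqrt{\bar f_1}\big)^2 .
\]
The derivative in the offset is bounded by $\sqrt m\,|\nabla|$. So \eqref{eq:static} and the logarithmic Sobolev and Poincar\'e inequalities on $\R/\Z$ give
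\begin{equation}\label{eq:f2}
H(\mu)\le2\nu(f_2\log f_2)+\Lambda(1+\mathcal I),\qquad\TV{\mu-\pi}\le\nu((f_2-1)_+)+\Lambda\sqrt{\mathcal I},
\end{equation}
and $N^{3/2}I_\nu(f_2)\le\Lambda\mathcal I$.

(i) Condition on the heights in $\mathbb G_\ell$, with $\ell$ of order $N^{3/4}$. The conditional law is log-concave with Hessian at least $c\ell^{-2}$. By the Bakry--\'Emery criterion, the conditional entropy is at most $C\ell^2I_\nu(f_2)$. Under $f_2\nu$, the increments along $\mathbb G_\ell$ have Lebesgue density at most $\Lambda^{m/\ell}$, since the $k_i$ are bounded by $\Lambda$. Under $\nu$, their density is at least $\exp(-C\sum(\log N+\ell u^2))$, where the sum runs over the slopes $u$ of the blocks. So their relative entropy is at most $\Lambda(N^{1/4}+N\mu(\delta^2))$.

For (ii) and (iii), we couple $\phi\sim\nu$ and $\zeta\sim\pi'$ so that
\begin{equation}\label{eq:KMT}
\E\exp\big(\|\phi-(h^\zeta(iR')/\sigma')_i\|/\Lambda\big)\le2 .
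\end{equation}
Proposition \ref{pro:transport} with $G=0$ maps $\phi$ to a Gaussian bridge. It moves $\phi$ by at most $A^2$, where $A\ge1$ is the least constant for which $\phi$ is $(A,0)$-flat. By log-concavity, $\P(A>x)\le N^Ce^{-cx^2}$. Next, a simple random walk bridge of length $N'$ can be coupled with a Brownian bridge so that their maximal distance $D$ satisfies $\E e^{cD}\le N^C$; see \cite[Theorem 1.4]{C}. Jensen's and H\"older's inequalities give \eqref{eq:KMT}.

Let $\mathsf P$ be the semigroup with generator $-\sum_i\partial_i^*\partial_i$ at time $\tau=N^{3/2}$. Since $\nu$ is log-concave, $I_\nu$ decreases along it, and $|\nabla\mathsf P\Psi|\le\sup|\Psi|/\sqrt{2\tau}$; see \cite{BGL}. So $\mathsf P\Psi$ is $N^{-1/4}\sup|\Psi|$-Lipschitz. Also $\mathsf P$ lowers the entropy of $f_2$ by at most $4\tau I_\nu(f_2)$, and moves it by at most $C\sqrt{\tau I_\nu(f_2)}$ in $L^1(\nu)$.

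For (ii), take $F_0=\mathsf P\log_+\mathsf Pf_2$. It is $\Lambda$-Lipschitz, $\nu(e^{F_0})\le3$, and $\nu(f_2\log f_2)\le\nu(f_2F_0)+\Lambda\mathcal I$. For (iii), take $F_0=\mathsf P1\{\mathsf Pf_2>1\}$, so that $\nu((f_2-1)_+)\le\nu((f_2-1)F_0)+\Lambda\sqrt{\mathcal I}$. Regard $F_0$ as a function of heights on $\Z_{N'}$ by evaluating them at the points $iR'$ and dividing by $\sigma'$. By \eqref{eq:distort}, \eqref{eq:f2} and \eqref{eq:KMT}, we can take $F=F_0/\Lambda$ in (ii) and $F=F_0$ in (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We use three steps. Recall that $H_t$ is non-increasing and $H_0\le CN$. If $H_t\le a+\Lambda\Delta_t$ for all integers $t\ge bT$ and some $a\ge1$, then $H_t-a$ contracts by the factor $\Lambda/(1+\Lambda)$ in time $bT$. So $H_t\le2a$ after time $\Lambda T$.

\emph{Step 1.} Average Lemma \ref{lem:witness}(i) over $[t-T,t]$. Proposition \ref{pro:flat} gives $H_t\le\Lambda(N^{1/4}+\Delta_t)$. So the entropy is at most $\Lambda N^{1/4}$ after time $\Lambda T$. By Markov's inequality, we can then change the law by $o(1)$ in total variation so that $\log f\le\Lambda N^{1/4}$. We restart from this law. The bound on $f$ persists for all times.

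\emph{Step 2.} Let $F$ be given by Lemma \ref{lem:witness}(ii) for $\mu_n$. Apply Proposition \ref{pro:compare} to $F/\Lambda$ on $[n-T,n]$. By \eqref{eq:distort}, the relevant $h^\zeta$ are $(\Lambda,C\delta(\eta))$-flat, and $F^+\le F+bR$. So Proposition \ref{pro:rare} applies, and
\[
H_n\le\Lambda N^{3/2}(I_n+X_n+X_{n-T})+\Lambda\sum_{i=n-T}^n(I_i+X_i).
\]
Averaging over $n\in[t-T,t]$ gives $H_t\le\Lambda(1+\Delta_t)$. So the entropy is at most $\Lambda$ after a further time $\Lambda T$.

\emph{Step 3.} For any fixed $A$, there is now some $t\le\Lambda b^AT$ with $\Delta_t\le b^{-A}$. By Proposition \ref{pro:flat}, some $n\in[t-T,t]$ satisfies
\[
N^{3/2}\big(I_n+\mu_n(\cB)+\mu_{n-T}(\cB)\big)\le\Lambda b^{-A},\qquad N^{3/2}X_n\le\Lambda .
\]
Let $F$ be given by Lemma \ref{lem:witness}(iii) for $\mu_n$. The TASEP mixes in time $O(N^{3/2})$ by \cite[Theorem 1.1]{SS}. Hence, uniformly in the initial state,
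\[
\log P_{\kappa T}e^{F^+/b}\le b^{-1}P_{\kappa T}F^++b^{-2}=b^{-1}(\pi'(F)+o(1)).
\]
Proposition \ref{pro:compare} for $F/b$ gives $\mu_n(F\circ\Phi_n)\le\pi'(F)+\Lambda b^{-A}+o(1)$. For $A$ large enough, we conclude that $\TV{\mu_n-\pi}=o(1)$, uniformly in the initial law.
\end{proof}

\subsection{Proof of the flatness in Proposition \ref{pro:flat}}\label{sec:flat}

Fix $\delta_0=b^{-A_0}\le R^{-2}$, with $A_0$ to be chosen, and let $Y_t=\mu_t(\delta>\delta_0)$. Note that $Y_t\ge\mu_t(\cB)$. We first bound $Y_t$ by a hydrodynamic argument. We then use the TASEP for the smaller deviations.

\begin{lemma}\label{lem:hydro}
There is a probability measure $w$ on $\{0,\dots,T\}$ such that for all integers $t\ge T$,
\[
Y_t\le\Lambda\sum_nw(n)I_{t-n}+\negl .
\]
Here the exponent in $\Lambda$ depends on $A_0$.
\end{lemma}

\begin{proof}
Let $\epsilon=\delta_0^4$ and $M=\epsilon^{-8}$, and let $C_0$ be a large constant. Call $[s,s+M]$ \textbf{calm} if for every $y$ there is a slope $u$ with
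\begin{equation}\label{eq:calm}
|h_{s'}(z)-h_s(y)-u(z-y)+(s'-s)j(\rho+u)|\le\epsilon M
\end{equation}
for $s'\in\{s,s+M\}$ and $|z-y|\le C_0M$.

\emph{Step 1: the interval fails to be calm with probability at most $\Lambda I_s+\negl$.} Fix $y$, and consider the process on $\Z$ started from $\pi^{\rho+u}$. For $s'=s$, use Hoeffding's inequality. For $s'=s+M$, replace the current at a bond by its average over $c\epsilon M$ bonds, at a cost of $\epsilon M/4$. This average is the time integral of a spatial average of local functions, plus a martingale with bounded jumps at bounded rate. So \eqref{eq:calm} fails at $y$ with probability at most $e^{-c\epsilon^3M}=e^{-cM^{5/8}}$.

Let $J$ be an interval of length $CM$ around $y$. Except with probability $e^{-M}$, sites outside $J$ do not influence \eqref{eq:calm}. Given the outside of $J$, choose $\rho+u$ as the density in $J$, moved into $[1/M,n_*-1/M]$. The conditional law in $J$ then has density at most $e^{C\sqrt M\log M}$ with respect to $\pi^{\rho+u}$. Indeed, the particle number has variance $O(M)$, the chemical potential is $O(\log M)$, and changing $O(\sqrt M)$ sites gives the required particle number. Now apply \eqref{eq:loceq}.

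\emph{Step 2: in calm intervals, the heights follow a Hopf--Lax formula.} Choose $a>0$ with $j''\le-c$ on $[\rho-a,\rho+a]$, and set
\[
W_s(z)=\max_{|u|\le a}\big(sj(\rho+u)-uz\big),\qquad S_sh(x)=\max_{y\in\R}\big(h(y)-W_s(x-y)\big).
\]
Then $W_0(z)=a|z|$, $S_sS_{s'}=S_{s+s'}$ and $D_nS_sh\le Cn^2/s$. Each $S_s$ is a contraction in the supremum norm. Let $h,h'$ be the heights at the two ends of a calm interval. We claim that
\[
|S_0h'-S_Mh|\le C\epsilon M .
\]
Since $W_s$ is $a$-Lipschitz, the slope in \eqref{eq:calm} at a maximizer $y$ for either expression satisfies $|u|\le a+C\epsilon$. So we may assume $|u|\le a$. If $y$ maximizes for $S_0h'(x)$, take $z=y-Mj'(\rho+u)$. Then $h(z)-W_M(y-z)\ge h'(y)-C\epsilon M$, which gives one inequality. If $y$ maximizes for $S_Mh(x)$, write $W_M(x-y)=W_M(z-y)+a|x-z|$ with $|z-y|\le C_0M$. Then $h'(z)\ge h(y)-W_M(z-y)-C\epsilon M$, which gives the other. In an interval that is not calm, the bound $CM$ holds instead, except with negligible probability.

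\emph{Step 3.} Suppose that for every power of two $i\le N/\epsilon$, at most $\epsilon i$ of the last $i$ intervals before time $t$ are not calm. By Step 1 and Markov's inequality, this fails with a probability bounded as in the lemma. Step 2 gives $|S_0h_t-S_sh_{t-s}|\le C\epsilon s$ for $s=iM$. Choosing $s$ of order $n/\sqrt\epsilon$, we get $D_nS_0h_t\le C\sqrt\epsilon\,n$ for $M\le n\le N/\sqrt\epsilon$. By Lemma \ref{lem:doubling}, all slopes of $S_0h_t$ over length $M$ are at most $C\sqrt\epsilon\log N$.

Between $x$ and its maximizer $y$, the function $S_0h_t$ has slope $\pm a$. So $|x-y|<M$, and \eqref{eq:calm} at $y$ gives $|h_t-S_0h_t|\le C\epsilon M$. Hence all slopes of $h_t$ over length $M$ are at most $\delta_0/2$.

Finally, consider an interval of length $M$ on which $h_t$ has slope $u$ with $|u|\le\delta_0$. Suppose that $|h_t(x)-h_t(y)-u(x-y)|>\frac b2|x-y|^{1/2}$ for two of its points. Given the outside of the interval, this has negligible probability under $\pi$, by Hoeffding's inequality and \eqref{eq:saddle}. By \eqref{eq:loceq}, we can exclude it for all intervals at a cost of $\Lambda I_t+\negl$. Then $h_t$ is $(b/2,\delta_0/2)$-flat, and so $\delta(\eta_t)\le\delta_0$.
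\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:flat}]
The first bound follows from \eqref{eq:production} and Lemma \ref{lem:hydro}. For the second, fix $\delta\in[N^{-1/2},\delta_0]$, and suppose that $\delta<\delta(\eta)\le2\delta$. Then $\delta\ge b/(2\sqrt N)$, and $h$ has an increment of at least $\max(b\sqrt n,\delta n)$ over some length $n\ge b^2/4\delta^2$. By \eqref{eq:distort}, $\phi=\Phi_t(\eta)$ has slope at least $c\delta$ in absolute value over a comparable length, and $\|\phi\|\le C\delta N$. Let $\epsilon=c\delta/\log N$. By Lemma \ref{lem:doubling}, there is a power of two $\ell\le CN$ with $\epsilon^2\ell\ge c\log^2N$ such that
\[
D(\phi):=\max_x\max_{\ell\le n<2\ell}D_n\phi(x)\ge\epsilon\ell .
\]
For such $\ell$, we apply Proposition \ref{pro:compare} to
\[
F=c_1\epsilon\min\big((D-\epsilon\ell/2)_+,\epsilon\ell/2\big)\qquad\text{with }s=\lceil32\ell/\kappa\epsilon\rceil\le T .
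\]

If the initial configuration has $\delta(\eta)\le\delta_0$, the relevant $h^\zeta$ are $(CbR,C\delta_0)$-flat. They therefore satisfy the assumption of Proposition \ref{pro:HL}. Taking the error there to be a small multiple of $\epsilon\ell$, we get $D\le\epsilon\ell/4$ at time $\kappa s$, except with probability $N^Ce^{-c\epsilon^2\ell}$. In that case $F^+=0$. So $F^{[s]}$ is negligible if $c_1$ is small. Dividing the bound of Proposition \ref{pro:compare} by $s$ gives
\[
\epsilon^3\,\mu_t(D\circ\Phi_t\ge\epsilon\ell)\le CY_{t-s}+\frac\Lambda s\sum_{n=t-s}^t(I_n+Y_n+\delta_0X_n)+\negl .
\]
Now sum over $\ell$ and over dyadic $\delta$. We obtain a probability measure $w'$ on $\{0,\dots,T\}$ with
\[
X_t\le2N^{-3/2}+\Lambda\sum_nw'(n)\big(I_{t-n}+Y_{t-n}+\delta_0X_{t-n}\big).
\]
Here the exponent in $\Lambda$ does not depend on $A_0$. So we can choose $A_0$ such that $\Lambda\delta_0\le\frac12$. Let $\Sigma_i=\sum_{n=t-iT}^tX_n$. By Lemma \ref{lem:hydro} and \eqref{eq:production},
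\[
\Sigma_i\le\Lambda(1+\Delta_t)+\tfrac12\Sigma_{i+1}\qquad\text{for }i\le b-3 .
\]
Iterate from $i=2$, and note that $2^{-b}bT$ is negligible.
\end{proof}

\section{Lower bounds on the mixing times}\label{sec:lower}

The lower bound follows from the same comparison, since the TASEP preserves a large oscillation of the heights for a time close to $N^{3/2}$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $O(\eta)=\|h\|/\sqrt{\chi N}$ and $O'(\phi)=\|\phi\|/(\sigma'\sqrt m)$. When $\delta(\eta)=N^{-1/2}$, \eqref{eq:distort} gives $O'(\Phi_t(\eta))=O(\eta)+o(1)$. By Lemma \ref{lem:decouple} and \eqref{eq:KMT}, the law of $O$ under $\pi$ converges to that of the range of a Brownian bridge. Fix $a$ such that $\pi(O\le a)\ge(1+\varepsilon)/2$ for large $N$.

Start from the density proportional to $\min(1,(O-a-4)_+)^2$. It is bounded by a constant, and $I_0\le C$. Hence $\mu_n(\delta>N^{-1/2})$ is negligible for all $n$, and $\sum_nI_n\le C$ by \eqref{eq:production}. Let $M$ be a power of $\log N$ with $M\ge b$, and set
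\[
F=M\min\big(1,(a+2-O')_+\big),\qquad s=\lfloor N^{3/2}M^{-6}\rfloor .
\]
Except with negligible probability, the relevant initial TASEP height functions are $(\Lambda,0)$-flat and satisfy $O'\ge a+4-o(1)$. For these, the maximum in Proposition \ref{pro:HL} at time $\kappa s$ differs from $h_0-\kappa s/4$ by $o(\sqrt N)$. Apply that proposition with the error $\sqrt N/b$. It shows that $O'\ge a+3$, and hence $F^+=0$, except with probability $e^{-M}$. So $F^{[s]}\le1$, and Proposition \ref{pro:compare} gives
\[
M\,\mu_s(O\le a)\le\Lambda ,
\]
where $\Lambda$ does not depend on $M$. Choosing $M=b\Lambda$, we get $\TV{\mu_s-\pi}\ge(1+\varepsilon)/2-o(1)>\varepsilon$.
\end{proof}

\end{document}
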